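\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title[A stable singularity on the physical vacuum boundary]
{Stable formation of a singularity on the physical vacuum boundary for the compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

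\begin{abstract}
We prove that a physical vacuum boundary can become singular in finite time while the gas behind it stays smooth, and that this behavior is stable. For every $\gamma>1$ and every dimension $d\ge2$ we find smooth data whose first singularity is a single point of the free boundary. These data form an open set among those that are irrotational in a fixed ball, and no symmetry is assumed. The acceleration and the curvature of the boundary blow up like $(T-t)^{-1}$, and the velocity gradient like $(T-t)^{-3/2}$. At the singular point the sound speed vanishes like the fourth root of the distance to the vacuum.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{The compressible Euler equations in Eulerian variables}
Consider an isentropic gas with pressure $\rho^\gamma$, $\gamma>1$, filling a bounded open set $\Omega(t)\subset\R^d$ that is surrounded by vacuum. Set
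$$\kappa=\gamma-1,\qquad \alpha=1/\kappa .$$
We use the enthalpy $h=\frac{\gamma}{\gamma-1}\rho^{\gamma-1}$ in place of the density, so the sound speed is $c=\sqrt{\kappa h}$. With $v$ the velocity, $D_t=\p_t+v\cdot\nabla$ and $\Gamma(t)=\p\Omega(t)$, the equations are
\begin{equation}\label{euler}
\begin{aligned}
&D_th+\kappa h\dv v=0,\qquad D_tv+\nabla h=0 &&\text{in }\Omega(t),\\
&h=0,\qquad D_t\text{ is tangent to the boundary} &&\text{on }\Gamma(t).
\end{aligned}
\end{equation}

\subsection{Physical vacuum}
The boundary is a \emph{physical vacuum} if $0<|\nabla h|<\infty$ on $\Gamma(t)$. Then $c\approx\dist(x,\Gamma(t))^{1/2}$, and the boundary particles have a finite, nonzero acceleration. We call $U=(h,v)\in C^\infty(\R^d)$ an \emph{admissible state} if
$$\Omega=\{h>0\}\neq\emptyset,\qquad \limsup_{|x|\to\infty}h<0,\qquad \nabla h\ne0\ \text{ on }\{h=0\}.$$
Only the values of $U$ on $\overline\Omega$ have a meaning. The extension to $\R^d$ is a way to compare states with different domains.

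Coutand, Lindblad and Shkoller \cite{CLS} proved short-time a priori estimates for \eqref{euler}, and local well-posedness followed in \cite{CS,JM,IT}. This theory does not say how a smooth solution ends. Shocks can form inside the gas, for reasons unrelated to the vacuum. The question specific to \eqref{euler} is whether the physical vacuum itself can break down first, and whether it can do so in a stable way. We show that it can.

\subsection{Fixing the boundary: hodograph variables}
Write $x=(x_0,y)$ and $v=(u,V)$, with $y,V\in\R^{d-1}$. For an irrotational flow we take
$$h,\qquad u,\qquad Y=y-tV$$
as independent variables. The vacuum boundary becomes the plane $\{h=0\}$. The flow is recovered from a single function $\chi(h,u,Y)$ by
\begin{equation}\label{hodo}
t=\chi_h,\qquad x_0=u\chi_h-\chi_u,\qquad y=Y+\chi_h\chi_Y,\qquad V=\chi_Y .
\end{equation}
Our solutions are smooth in these variables. They become singular because the Jacobian $J$ of \eqref{hodo} vanishes at one point of $\{h=0\}$.

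\subsection{The model singularity}
For planar flows $\chi$ solves the linear equation $\chi_{uu}=\chi_h+\kappa h\chi_{hh}$, and $J=t_u^2-\kappa ht_h^2$. One family of solutions has
$$t=t_1+au+\frac{u^3}{3}+\frac{2uh}{\gamma},\qquad J=\Big(a+u^2+\frac{2h}{\gamma}\Big)^2-\frac{4\kappa hu^2}{\gamma^2},$$
with constants $t_1$ and $a$. If $a>0$, then $J>0$. If $a<0$, then $J$ vanishes along curves that run into the gas. Only for $a=0$ is the zero of $J$ an isolated boundary point, so in this family a boundary singularity is a threshold case.

Transverse directions remove the need for tuning. Write $Y=(Y_1,Y')$ and let the parameters vary:
$$a=Y_1+|Y'|^2,\qquad t_1=-Y_1 .$$
The slices with $a<0$ are now delayed, and the first zero of $J$ is the origin. This configuration is described by open conditions. The argument is formal, since it ignores $Y$-derivatives in the equation. Controlling them is the main task of the paper.

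\subsection{Main Result}
Let $\mathrm{II}$ be the second fundamental form of $\Gamma(t)$.

\begin{theorem}\label{main}
Let $d\ge2$ and $\gamma>1$. There are an admissible irrotational state $U^\sharp$, an initial time $t_0$, a ball $B$, an integer $k$ and a number $\delta_*>0$ with the following property. Let $U_0=(h_0,v_0)$ be any admissible state with
$$\|U_0-U^\sharp\|_{C^k(\R^d)}\le\delta_*,\qquad \curl v_0=0\ \text{ in }B\cap\{h_0>0\}.$$
Then the smooth solution of \eqref{euler} with $U(t_0)=U_0$ has a finite maximal time of existence $T$, and the following statements hold.
\begin{enumerate}
\item The functions $h$ and $v$ extend continuously to $t=T$, and $\Gamma(T)$ is an embedded $C^1$ hypersurface. There is a point $x_*\in\Gamma(T)$ such that, away from $(T,x_*)$, the solution and its boundary are $C^\infty$ up to $t=T$ and the physical vacuum condition holds.
\item As $t\uparrow T$,
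\begin{gather*}
\|\nabla h\|_{L^\infty(\Omega(t))}\approx\|D_tv\|_{L^\infty(\Gamma(t))}\approx\|\mathrm{II}\|_{L^\infty(\Gamma(t))}\approx(T-t)^{-1},\\
\|\nabla v\|_{L^\infty(\Omega(t))}\approx\|\dv v\|_{L^\infty(\Gamma(t))}\approx(T-t)^{-3/2}.
\end{gather*}
\item The sound speed $c(T,\cdot)$ is of class $C^{1/4}$. Along a curve in $\Omega(T)$ that ends at $x_*$,
$$c(T,x)\approx|x-x_*|^{1/4}\approx\dist(x,\Gamma(T))^{1/4}.$$
\item Near $(T,x_*)$, for $t\le T$, the solution is given by \eqref{hodo} with a function $\chi$ that is $C^\infty$ up to and including the singular point.
\end{enumerate}
\end{theorem}

Thus the density stays bounded, the boundary does not touch itself, and no singularity forms inside the gas up to and including time $T$. For $d=2$ and $\gamma=2$ the theorem gives a stable shoreline singularity for the shallow water equations. This holds over a flat bottom and, after passing to a uniformly accelerated frame, on a plane beach.

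\subsection{History of prior results}
The estimates of \cite{CLS} were followed by the existence theorems of Coutand and Shkoller \cite{CS} and of Jang and Masmoudi \cite{JM}. Ifrim and Tataru \cite{IT} added continuous dependence, low regularity and a continuation criterion. Global expanding solutions were constructed by Had\v zi\'c and Jang \cite{HJ} and by Shkoller and Sideris \cite{SS}.

Away from vacuum, singularity formation is understood in much more detail. Sideris \cite{Si} proved that smooth solutions break down. Stable shock formation without symmetry goes back to Alinhac \cite{Al} and Christodoulou \cite{Ch}; see \cite{LS,BSV} for flows with vorticity and \cite{AS,KWYY} for recent work. Implosions were constructed in \cite{MRRS}.

At a vacuum boundary the results are of three kinds.

First, Liu and Yang \cite{LY} studied the loss of regularity of one-dimensional flows whose sound speed is smooth up to the vacuum. Jang, Liu and Masmoudi constructed self-similar waiting time solutions \cite{JLM1}, and then a finite-codimensional set of data with gradient blow-up on the boundary \cite{JLM2}. The latter is the closest theorem to ours. It is one-dimensional, and its boundary is at rest and is not a physical vacuum before the blow-up.

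Second, there are exactly radial, self-similar flows in which a cavity shrinks to a point; see \cite{JT,Ki} and their references. These works construct profiles and do not prove stability.

Third, in one dimension the hodograph transformation linearizes the equations \cite{CF}. Carrier and Greenspan \cite{CG} used it for waves on a beach and identified breaking with the vanishing of the Jacobian, which may happen at the shoreline; see also \cite{Ca,Pa}. The planar mechanism described above belongs to this classical theory.

To our knowledge, Theorem \ref{main} is the first result in which the first singularity forms on a physical vacuum boundary for an open set of data without symmetry.

\subsection{The method and its scope}
The equation for $\chi$ is fully nonlinear and degenerates in two ways. To leading order its principal part is
$$-\p_u^2+\kappa h\,\p_h^2+\kappa hJ\,\Delta_Y .$$
The factor $h$ is the vacuum degeneracy. The factor $J$ makes the equation only weakly hyperbolic at the singular point, and $J$ is not monotone along the flow. We construct a weight, of size between $(T-t)^{3K/2}$ and $(T-t)^{K/2}$, for which the energy estimates close with $K$ \emph{independent of the number of derivatives}. The weight is then removed at the cost of a fixed number of derivatives. This is possible because the tilt $t_1=-Y_1$ makes $t$ a regular coordinate in hodograph space.

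Several ideas are borrowed. Resolving a singularity by a degenerate change of variables is Alinhac's geometric blow-up \cite{Al}. Letting the top-order energy grow and descending to bounded norms is due to Christodoulou \cite{Ch}. A fixed loss of derivatives is familiar for weakly hyperbolic equations \cite{Ol}. Raising the power of $h$ with each normal derivative comes from \cite{JM}.

We use irrotationality near the singular point in an essential way, and we do not prove stability under perturbations that carry vorticity or entropy there. We also do not continue the solution past $T$.

\section{Notation and the local theory}

\subsection{Notation}
Hodograph space has coordinates $q=(h,z)$, where $z=(u,Y)$ and $Y=(Y_1,Y')$. For $d=2$ there is no $Y'$. The indices $\mu,\nu$ run over all components of $q$, the indices $a,b$ from $0$ to $d-1$, and $i,j$ from $1$ to $d-1$. Repeated indices are summed. We write $\p_i=\p/\p Y_i$ and $t_i=\p_it$. The symbols $\nabla$ and $\dv v$ refer to the physical variable $x$. For a vector field $L$ on hodograph space, $\dv L=\p_\mu L^\mu$. For a multi-index $\beta$, $n(\beta)$ is the number of $h$-derivatives in $\p^\beta$. The ball of radius $r$ about the origin of $\R^d$ is $B_r$.

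\subsection{Local well-posedness}
We use the following consequence of \cite[Theorems 1--4]{IT}. Those results hold for all $d$ and $\gamma$ in a scale of weighted spaces $\mathcal H^{2k}$, whose intersection is $C^\infty(\overline\Omega)$.

\begin{theorem}[\cite{IT}]\label{lwp}
Every admissible state launches a unique solution of \eqref{euler} that is smooth up to the boundary and admissible at each time of a maximal interval $[t_0,T)$. If $t_1<T$ and a sequence of data converges to the given state in every $C^k(\R^d)$, then the corresponding solutions eventually exist on $[t_0,t_1]$. After suitable extension to $\R^d$, they converge there with all derivatives.
\end{theorem}

\subsection{Finite speed of propagation}
The next lemma is an instance of the relative energy method \cite{Da}.

\begin{lemma}\label{speed}
For each $M$ there is $c_M$ with the following property. Let two smooth physical vacuum solutions be defined for $t_0\le t\le t_1$ near a closed ball of radius $r$, with $h+|v|\le M$ in the gas. If they agree in the ball at time $t_0$, then at time $t$ they agree in the concentric ball of radius $r-c_M(t-t_0)$.
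\end{lemma}

\begin{proof}
Call the solutions $(h,v)$ and $(\tilde h,\tilde v)$. Extend the second smoothly, with $|\tilde h|+|\tilde v|\le2M$, so that outside its gas region $-\tilde h$ is comparable to the distance from that region. The residuals $e_1,e_2$ of the two equations in \eqref{euler} then vanish where $\tilde h\ge0$ and are $O(|\tilde h|)$ elsewhere. Put
\begin{gather*}
\rho=h_+^\alpha,\qquad P(h)=\frac{h_+^{\alpha+1}}{\alpha+1},\qquad w=v-\tilde v,\\
H=P(\tilde h)-P(h)-\rho(\tilde h-h)\ge0,\qquad \mathcal E=\tfrac12\rho|w|^2+H .
\end{gather*}
A computation gives
$$\p_t\mathcal E+\dv\big[\mathcal E\tilde v+\rho(\tfrac12|w|^2+h-\tilde h)w\big]
=-\rho\,w\cdot(w\cdot\nabla)\tilde v-\kappa H\dv\tilde v-\rho(e_1+w\cdot e_2).$$
Where $\tilde h<0$ we have $H\ge\rho|\tilde h|$, so the right side is $O(\mathcal E)$. By homogeneity and convexity, $\rho(h-\tilde h)^2\lesssim(h+|\tilde h|)H$. Hence the flux is at most $c_M\mathcal E$. Integration over the cone and Gronwall's inequality give $\mathcal E=0$ there.
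\end{proof}

\section{The equation in hodograph variables}\label{sec:hodo}

\subsection{The potential $\chi$}
Given a smooth $\chi$, let $\Phi(q)=(t,x)$ and $v=(u,V)$ be defined by \eqref{hodo}. Set
\begin{equation}\label{phi}
\phi=\chi-\big(h+\tfrac12u^2-\tfrac12|V|^2\big)t+ux_0 .
\end{equation}
Then $d\phi=v\cdot dx-(h+\frac12|v|^2)\,dt$. Wherever $\Phi$ is invertible, this says that $v=\nabla\phi$ and that Bernoulli's law holds, which gives the momentum equation.

Conversely, for an irrotational solution the form
\begin{equation}\label{dchi}
t\,dh+(ut-x_0)\,du+V\cdot dY,\qquad Y=y-tV,
\end{equation}
is closed. Wherever $\Theta(t,x)=(h,u,Y)$ is invertible, it is the differential of a function $\chi$ with $\Phi=\Theta^{-1}$.

The forms $\omega_a=dx_a-v_a\,dt$ are
$$\omega_0=t\,du-d\chi_u,\qquad \omega_i=dY_i+t\,d\chi_{Y_i},\qquad\text{and}\qquad d\omega_a=dt\wedge dv_a .$$
For a vector field $L$ we write $\omega(L)=(\omega_a(L))_a\in\R^d$. With $dq=dh\wedge du\wedge dY_1\wedge\dots\wedge dY_{d-1}$, define $J$ and $F[\chi]$ by
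$$dt\wedge\omega_0\wedge\dots\wedge\omega_{d-1}=J\,dq,\qquad
d\big(h^\alpha\omega_0\wedge\dots\wedge\omega_{d-1}\big)=h^{\alpha-1}F[\chi]\,dq .$$
Thus $J$ is the Jacobian of $\Phi$. Where $J\neq0$,
\begin{equation}\label{mass}
h^{\alpha-1}F[\chi]=J\,\big(\p_th^\alpha+\dv(h^\alpha v)\big),
\end{equation}
so conservation of mass is the equation $F[\chi]=0$.

\begin{lemma}\label{structure}
Let $F_1[\chi]=\alpha(\chi_h-\chi_{uu})+h\chi_{hh}$.
\begin{enumerate}
\item $F$ is affine in $\chi_{uu}$, and
$$F=\alpha\det\big(\omega_a(\p_{z_b})\big)+h\big(P_0\chi_{hh}+P^{ab}\chi_{hz_a}\chi_{hz_b}\big),$$
where the determinant, $P_0$ and $P^{ab}$ are polynomials in $\chi_h$ and $\p_z^2\chi$.
\item Each monomial of $F-F_1$ contains at least two differentiations in $Y$.
\item $F$ is homogeneous of degree $2$ if $h,u,Y,\chi$ are given the degrees $2,1,3,4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The determinant comes from $d(h^\alpha)$. The other terms are
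$$\pm h^\alpha\,dt\wedge dv_a\wedge\bigwedge_{b\ne a}\omega_b .$$
If the factor $dh$ is taken from $dt$, we get $\chi_{hh}$. Otherwise we get one factor $\chi_{hz}$ from $dt$ and one from the form that supplies $dh$. Also, $\chi_{uu}$ occurs only in $\omega_0$. This proves (1). For (2), note that $F=F_1$ when $\chi$ is independent of $Y$, and that $F$ commutes with $Y\mapsto-Y$. For (3), note that $t$ has degree $2$ and each $\omega_a$ has degree $3$.
\end{proof}

\subsection{The linearized operator}
Write the linearization of $F$ at $\chi$ as $G^{\mu\nu}\p_\mu\p_\nu+F_{\chi_h}\p_h$, with $G$ symmetric. By Lemma \ref{structure}, $G^{h\nu}$ is divisible by $h$. For $\theta>0$ put
$$\cL_\theta f=h^{1-\theta}\p_\mu\big(h^{\theta-1}G^{\mu\nu}\p_\nu f\big).$$

\begin{lemma}\label{linear}
Suppose that $F[\chi]=0$ and that $J\ne0$ on a dense set. Then the linearization of $F$ at $\chi$ is $\cL_\alpha$, and where $J\neq0$,
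\begin{equation}\label{G}
G=J\big(-\alpha D_t\otimes D_t+h\,\p_{x_a}\otimes\p_{x_a}\big).
\end{equation}
\end{lemma}

\begin{proof}
Work near a point where $hJ\ne0$, and vary $\chi$ in the direction $f$. Differentiate \eqref{phi} at fixed $q$, using the formula for $d\phi$ and $y=Y+tV$. The variations of $t$, $x$ and $V$ cancel, and the variation of $\phi$ at fixed $(t,x)$ is again $f$. Hence $h$ and $v$ vary by $-D_tf$ and $\nabla f$. The bracket in \eqref{mass} vanishes, so the variation of $h^{\alpha-1}F$ is $J$ times the space-time divergence of the vector field
$$h^{\alpha-1}\big(-\alpha(D_tf)D_t+h\nabla f\cdot\nabla\big).$$
Writing this divergence in the coordinates $q$ proves both claims. The first extends to all points by continuity.
\end{proof}

\subsection{Geometric identities}
Suppose that $G^{hh}/h>0$ and $G^{uu}<0$. Completing squares, first in $h$ and then in $u$, gives
\begin{equation}\label{frame}
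G=-g_0\,L_0\otimes L_0+hg_1\,L_1\otimes L_1+S^{ij}\,\p_i\otimes\p_j .
\end{equation}
Here $g_1=G^{hh}/h$, $L_1=G^{h\nu}\p_\nu/G^{hh}$, and $L_0-\p_u$ has only $Y$-components. In particular
$$L_0h=0,\qquad L_0u=1,\qquad L_1h=1,\qquad \cL_\theta=\cL_\alpha+(\theta-\alpha)g_1L_1 .$$
All coefficients in \eqref{frame} are smooth functions of $h$, $\chi_h$ and $\p^2\chi$. Define
$$\lambda=L_0t,\qquad m=L_1t,\qquad \pi_i=\omega_a(\p_i)\,\omega_a-\kappa ht_i\,dt,\qquad \hat g_{ij}=\pi_i(\p_j).$$
For planar flows $\lambda=t_u$ and $m=t_h$. Below, $(\hat g_{ij})$ is always close to the identity, and $(\hat g^{ij})$ is its inverse.

\begin{lemma}\label{identities}
Under the hypotheses of Lemma \ref{linear},
\begin{gather}
\pi_i(L_0)=\pi_i(L_1)=0,\qquad S^{ij}=hJ\hat g^{ij},\label{I1}\\
|\omega(L_0)|^2=h\big(\kappa\lambda^2-J/g_0\big),\qquad |\omega(L_1)|^2=J/g_1+\kappa hm^2,\label{I2}\\
J\big(\alpha+h\hat g^{ij}t_it_j\big)=g_0\lambda^2-hg_1m^2,\label{I3}\\
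g_0L_0\lambda=(\alpha+1)g_1m-\lambda\dv(g_0L_0)\qquad\text{on }\{h=0\}.\label{I4}
\end{gather}
Where $J\ne0$ we also have
\begin{gather}
hJ\,\p_{x_a}=-g_0\,\omega_a(L_0)L_0+hg_1\,\omega_a(L_1)L_1+S^{ij}\omega_a(\p_i)\p_j,\label{I5}\\
J\nabla h=g_1\,\omega(L_1),\qquad J\dv v=g_1m .\label{I6}
\end{gather}
\end{lemma}

\begin{proof}
By continuity we may work where $hJ\ne0$. By \eqref{G}, $JG^{-1}$ is the acoustic metric $g=-\kappa\,dt^2+h^{-1}\sum_a\omega_a^2$, and $\pi_i=h\,g(\p_i,\cdot)$. Inverting the block diagonal form \eqref{frame} gives \eqref{I1}, together with
$$g(L_0,L_0)=-J/g_0,\qquad g(L_1,L_1)=J/(hg_1).$$
These two relations are \eqref{I2}. Evaluating $G(dt,dt)$, $G(\omega_a,\cdot)$ and $G(dh,dt)$ by both \eqref{G} and \eqref{frame} gives \eqref{I3}, \eqref{I5} and the formula for $\dv v$. The formula for $\nabla h$ is \eqref{I5} applied to $h$.

Finally, $G(dt,\cdot)=-\alpha JD_t$. Therefore
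$$\cL_\alpha t=-\alpha J\big((\alpha-1)h^{-1}D_th+\dv v\big)=-J\dv v=-g_1m .$$
By \eqref{frame} and \eqref{I1}, $\cL_\alpha t=-\dv(g_0\lambda L_0)+\alpha g_1m+O(h)$. Letting $h\to0$ gives \eqref{I4}.
\end{proof}

\section{The reference singularity}

Give $u$ and $Y'$ the \emph{weight} $1$, and give $h$ and $Y_1$ the weight $2$. Let $\cO_k$ be the set of analytic germs at $q=0$ whose Taylor monomials all have weight at least $k$. The polynomial
$$\chi^\flat=-Y_1\Big(h+\frac{u^2}{2}\Big)+\big(Y_1+|Y'|^2\big)\Big(uh+\frac{u^3}{6}\Big)+\frac{u^5}{60}+\frac{u^3h}{3}+\frac{uh^2}{\gamma}$$
belongs to $\cO_4$ and solves $F_1[\chi^\flat]=0$.

\begin{proposition}\label{reference}
Near $q=0$ there is an analytic solution $\chi^0\in\chi^\flat+\cO_6$ of $F=0$, with $J\not\equiv0$. At the origin $g_0=\alpha$, $g_1=1$, $L_0=\p_u$, $L_1=\p_h$ and $\hat g_{ij}=\delta_{ij}$. Moreover,
\begin{equation}\label{jets}
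\begin{aligned}
t&=-Y_1+\cO_3, & y_1+t&=u\big(-t+|Y'|^2+\tfrac13u^2+\tfrac{2}{\gamma}h\big)+\cO_4,\\
m&=\tfrac{2}{\gamma}u+\cO_2,\qquad & \lambda&=-t+u^2+|Y'|^2+\tfrac{2}{\gamma}h+\cO_3 .
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Each component of $Y$ has degree $3$ in Lemma \ref{structure}(3), but weight at most $2$. So for $\chi\in\cO_4$, a monomial of degree $k$ with $l$ differentiations in $Y$ belongs to $\cO_{k+l}$. By Lemma \ref{structure},
\begin{equation}\label{weights}
\begin{gathered}
F[\chi]-F_1[\chi]\in\cO_4,\qquad G^{uu}+\alpha\in\cO_2,\qquad G^{hh}/h-1\in\cO_2,\\
G^{hu}/h\in\cO_1,\qquad G^{hi}/h\in\cO_2,\qquad G^{ui}\in\cO_3 .
\end{gathered}
\end{equation}
In particular $\{u=0\}$ is noncharacteristic at the origin. Let $\chi^0$ be the Cauchy--Kovalevskaya solution that has the same Cauchy data as $\chi^\flat$ on $\{u=0\}$.

We claim that for every $k\ge2$ we can write $\chi^0=\tilde\chi+u^kf$, with $\tilde\chi\in\chi^\flat+\cO_6$ and $f$ analytic. This holds for $k=2$. If it holds for $k$, then
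$$0=F[\chi^0]\equiv F[\tilde\chi]+k(k-1)G^{uu}u^{k-2}f\pmod{u^{k-1}},$$
and $F[\tilde\chi]\in\cO_4$ by \eqref{weights}. Since $G^{uu}(0)\neq0$, it follows that $u^kf\in\cO_6$ modulo $u^{k+1}$. This proves the claim, so $\chi^0\in\chi^\flat+\cO_6$. Hence
$$t=-Y_1+(Y_1+|Y'|^2)u+\tfrac13u^3+\tfrac2\gamma uh+\cO_4 .$$
By \eqref{weights}, $\lambda=t_u+\cO_3$ and $m=t_h+\cO_2$. Also $y_1=Y_1+\cO_4$. This gives \eqref{jets}, and the values at the origin follow from \eqref{weights}.

On the line $u=h=Y'=0$, the Cauchy data and the equation give
\begin{equation}\label{axis}
dt=Y_1\,du-dY_1,\qquad \omega_0=-Y_1\,dh,\qquad \omega_i\equiv dY_i \pmod{dh}.
\end{equation}
Hence $J=Y_1^2$ on this line.
\end{proof}

\section{The geometry near the singular point}\label{sec:geom}

\subsection{Charts}
Put $s=(u,Y')$, $p=(s,h)$ and
$$\cB_\epsilon=\{p:\ |u|\le\epsilon,\ |Y'|\le\epsilon,\ 0\le h\le\epsilon^2\}.$$
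The faces of $\cB_\epsilon$ other than $\{h=0\}$ are called \emph{lateral}. We take $\epsilon$ small depending on $\gamma$ and $d$, then $\tau_0$ small depending on $\epsilon$, and then $\delta$ small depending on $\tau_0$. In this section implicit constants depend only on $\gamma$ and $d$, and $o(1)$ denotes a quantity that tends to zero with $\epsilon$.

\begin{definition}\label{chart}
Let $-\tau_0<\tau\le\tau_0$. A \emph{chart up to time $\tau$} is a smooth solution $\chi$ of $F=0$ on a compact set $D\subset\{h\ge0\}$ such that
\begin{enumerate}
\item $q\mapsto(t,p)$ is a diffeomorphism from $D$ onto $[-\tau_0,\tau]\times\cB_\epsilon$;
\item $\|\chi-\chi^0\|_{C^4(D)}\le\delta$;
\item $J\ne0$ on a dense subset of $D$, and $\lambda\ge0$ on $\{h=0\}$.
\end{enumerate}
\end{definition}

We write $\hat\p$ for derivatives in the coordinates $(t,p)$, and set
$$\sigma=\tau-t,\qquad \Phi(q)=(t,X_t(p)).$$
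By \eqref{jets} and conditions (1) and (2),
\begin{equation}\label{open}
\hat\p_t\lambda=-1+o(1),\quad \hat\p_h\lambda=\tfrac2\gamma+o(1),\quad \hat\p_s^2\lambda=2I+o(1),\quad \hat\p_sm=\tfrac2\gamma\hat\p_su+o(1).
\end{equation}
Also $\hat\p_s\lambda=O(\tau_0+\delta)$ at $p=0$. So $s\mapsto\lambda(t,s,0)$ has a unique minimum point $s_*(t)=(u_*,Y'_*)=O(\tau_0+\delta)$. Its minimum value $\lambda_*(t)$ satisfies
\begin{gather}
\lambda_*'=-1+o(1),\qquad \lambda_*(t)=-t+O(\tau_0^2+\delta),\label{lstar}\\
\lambda=\lambda_*(t)+(1+o(1))\big(|s-s_*(t)|^2+\tfrac2\gamma h\big).\label{lambda}
\end{gather}
For $\chi^0$ we have $s_*(0)=0$ and $\lambda_*(0)=0$, and $J\neq0$ on a dense set by analyticity. Hence $\chi^0$ is a chart up to time $0$.

\subsection{The Jacobian and the frame}

\begin{lemma}\label{geometry}
Every chart satisfies
\begin{gather}
m=\tfrac2\gamma(u-u_*)+o(1)|s-s_*|+O(\lambda),\qquad \sigma+h+m^2\lesssim\lambda,\label{G1}\\
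hg_1m^2\le\tfrac12g_0\lambda^2,\qquad J\approx\lambda^2,\label{G2}\\
|L_0\lambda|\lesssim\lambda^{1/2},\qquad |\p J|\lesssim\lambda,\qquad |L_0J|\lesssim\lambda^{3/2},\label{G3}\\
|\omega(L_0)|\lesssim h\lambda^{1/2},\qquad |\omega(L_1)|\approx\lambda,\label{G4}\\
[L_0,L_1]=c_0L_0+c_i\p_i,\qquad |c_0|\lesssim1,\qquad |c_i|\lesssim\lambda^{1/2}.\label{G5}
\end{gather}
\end{lemma}

\begin{proof}
Since $\lambda_*(\tau)\ge0$, \eqref{lstar} gives $\lambda_*(t)\ge\sigma/2$. Since $L_0h=0$,
\begin{equation}\label{L0l}
L_0\lambda=\lambda\,\hat\p_t\lambda+(L_0s)\cdot\hat\p_s\lambda .
\end{equation}
At the point $(t,s_*,0)$ the last term vanishes, so \eqref{I4} gives $m=O(\lambda_*)$ there. Together with \eqref{open} and \eqref{lambda}, this proves \eqref{G1}.

By \eqref{lambda} and the inequality of arithmetic and geometric means, $h|s-s_*|^2\le(\gamma/8+o(1))\lambda^2$. Since $g_1/g_0=\kappa+o(1)$,
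$$hg_1m^2\le\Big(\frac{\kappa}{2\gamma}+o(1)\Big)g_0\lambda^2 .$$
As $\kappa<\gamma$, the first claim in \eqref{G2} follows. The second then follows from \eqref{I3}.

In \eqref{L0l} we have $|\hat\p_s\lambda|\lesssim|s-s_*|+h\lesssim\lambda^{1/2}$. This gives the first bound in \eqref{G3}. The other two follow by differentiating \eqref{I3} and using \eqref{G1} and $L_0h=0$. Next, \eqref{I3} gives $\kappa\lambda^2-J/g_0=O(h\lambda)$, so \eqref{G4} follows from \eqref{I2}.

The bracket $[L_0,L_1]$ annihilates $h$, so it has the form stated in \eqref{G5}. By \eqref{I1},
$$\hat g_{ij}c_j=\pi_i([L_0,L_1])=-d\pi_i(L_0,L_1).$$
Because $d\omega_a=dt\wedge dv_a$, every term of $d\pi_i$ contains a factor $dt$ or $\omega_a$. On $L_0$ and $L_1$ these forms are $O(\lambda^{1/2})$, by \eqref{G1} and \eqref{G4}.
\end{proof}

\subsection{The flow described by a chart}

\begin{lemma}\label{physical}
For every chart, at the points where $\lambda>0$,
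\begin{equation}\label{P1}
-\p_{x_0}h\approx|\nabla h|\approx\lambda^{-1},\qquad |\nabla v|\lesssim\lambda^{-3/2}.
\end{equation}
There is $r=r(\epsilon)>0$ such that for each $t\in[-\tau_0,\tau]$,
$$X_t(\cB_\epsilon)\cap B_r=\{x\in B_r:\ x_0\le\eta(t,y)\},$$
and each point of this set has exactly one preimage. The function $\eta(t,\cdot)$ is $C^1$, and its graph is the image of $\{h=0\}$. Where $\lambda>0$ it is smooth and $|\nabla_y^2\eta|\approx\lambda^{-1}$.
\end{lemma}

\begin{proof}
The bounds on $|\nabla h|$ and $|\nabla v|$ follow from \eqref{I5}, \eqref{I6}, \eqref{G2} and \eqref{G4}. The vectors $\omega(\p_i)$ are within $o(1)$ of the unit vectors in the $y_i$-directions. By \eqref{I1},
$$\omega(\p_i)\cdot\omega(L_1)=\kappa ht_im=o(1)\lambda .$$
So $\omega(L_1)$, and with it $\nabla h$, is nearly parallel to the $x_0$-axis. The sign of $\p_{x_0}h$ is constant, and \eqref{axis} at $(t,p)=(-\tau_0,0)$ shows that it is negative. This proves \eqref{P1}.

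The map $X_t$ has Jacobian of size $J$. At fixed $t$ and $h$ we therefore have
\begin{equation}\label{dyds}
|\det(\p y/\p s)|\approx J\,|\p_{x_0}h|\approx\lambda ,
\end{equation}
and the sign of the determinant is constant. Note that $\lambda$ vanishes at one point at most.

Fix $t$ and $y$ with $|y_1+t|\le\epsilon^3/4$ and $|y'|\le\epsilon/2$, and fix $h\in[0,\epsilon^2]$. Since $y'=Y'+t\chi_{Y'}$ and $|t|\le\tau_0$, the value of $y'$ determines $Y'$ as a function of $u\in[-\epsilon,\epsilon]$. Along this curve $y_1$ is strictly monotone by \eqref{dyds}. By \eqref{jets}, $\pm(y_1+t)>\epsilon^3/4$ at $u=\pm\epsilon$. So exactly one $s$ gives the prescribed $y$.

Thus the preimage of the line over $y$ is a curve parametrized by $h\in[0,\epsilon^2]$. Along it $-dx_0/dh\approx\lambda\gtrsim h$. So $x_0$ decreases strictly from a value $\eta(t,y)$, by a total amount $\gtrsim\epsilon^4$.

On $\{h=0\}$ both $\p_i$ and $D_t$ are tangent to the boundary, so $\omega(\p_i)$ is tangent to the graph of $\eta$:
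\begin{equation}\label{slope}
\omega_0(\p_i)=\eta_{y_j}\,\omega_j(\p_i).
\end{equation}
Hence $\nabla_y\eta$ is a smooth function of $q$, of size $o(1)$. As $q$ depends continuously on $(t,y)$, the graph is $C^1$. Since $X_t(0)=O(\tau_0+\delta)$, the description of the image follows with $r$ a small multiple of $\epsilon^4$.

Finally, \eqref{dyds} gives $|\nabla_y^2\eta|\lesssim\lambda^{-1}$. For $\chi^0$, \eqref{slope} reads $\eta_{y_1}=u+\cO_2$. The vector $L_0-\lambda\hat\p_t$ is tangent to $\{t=\text{const},\,h=0\}$, and the derivative of $\eta_{y_1}$ along it is $1+o(1)$. By \eqref{G4} its image under $d\Phi$ has length $O(\lambda)$. So $|\nabla^2_y\eta|\gtrsim\lambda^{-1}$.
\end{proof}

\section{The a priori estimates}

Let $\chi$ be a chart and $\psi=\chi-\chi^0$. Fix $\tau_1\in(0,\tau_0)$, assume that $\delta\ll\tau_1$, and define the \emph{collar}
$$\cK=\{q\in D:\ p\notin\cB_{\epsilon/2}\ \text{ or }\ t\le-\tau_0+\tau_1\}.$$
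The collar stays away from the singular point. For an integer $C_0=C_0(\gamma,d)$, fixed in \eqref{C0} below, let
\begin{equation}\label{norm}
\|\psi\|_{(N)}=\max_{|\beta|\le N-C_0}\ \sup_D\ h^{\frac12(|\beta|+n(\beta)-N+C_0)_+}\,|\p^\beta\psi| .
\end{equation}
This norm increases with $N$, and it controls the $C^l$ norm when $2l\le N-C_0$.

\begin{proposition}\label{apriori}
For every $N\ge3C_0+10$,
$$\|\psi\|_{(N)}\le C\big(\|\psi\|_{C^{N+2}(\cK)}+\|\psi\|_{(N-1)}^2\big).$$
The constant depends on $\gamma,d,N,\epsilon,\tau_0,\tau_1$ and on an upper bound for $\|\psi\|_{(N-1)}$. It does not depend on $\tau$, on $\delta$, or on a lower bound for $J$.
\end{proposition}

The proof occupies this section. All integrals are over $D$ with respect to $dq$. A \emph{test function} is a smooth function on $D$ that vanishes near the lateral faces and near $\{t=-\tau_0\}$. No condition is imposed at $h=0$ or at $t=\tau$.

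\subsection{The weight}
For large constants $K$ and $A$, set
$$w=\sqrt\sigma\,\big(\sqrt{\sigma+m^2}-m\big),\qquad W=w^Ke^{-Au}.$$
Then $\sigma^{3/2}\lesssim w\lesssim\sigma^{1/2}$. With $\varpi=\sqrt{\sigma+m^2}$,
\begin{equation}\label{xi}
\xi:=-d\log W=K\Big[\frac{dm}{\varpi}+\Big(1+\frac{m}{2\varpi}\Big)\frac{dt}{\sigma}\Big]+A\,du .
\end{equation}
Write $\xi_0=\xi(L_0)$ and $\xi_1=\xi(L_1)$. The conditions
\begin{equation}\label{cone}
\xi_0\ge0,\qquad hg_1\xi_1^2+S(\xi,\xi)\le\tfrac9{16}g_0\xi_0^2
\end{equation}
define a convex cone of covectors. It contains $dt$, by \eqref{G2} and because $S=O(h\lambda^2)$. It contains $dm$ and $du$, because $L_0m=2/\gamma+o(1)$, $L_0u=1$ and $h$ is small. So $\xi$ satisfies \eqref{cone}.

Moreover $\xi_0=K\Lambda+A$, where by \eqref{G1}
\begin{equation}\label{Lambda}
\Lambda=\frac{L_0m}{\varpi}+\Big(1+\frac m{2\varpi}\Big)\frac\lambda\sigma\approx\frac1\varpi+\frac\lambda\sigma\gtrsim\lambda^{-1/2}.
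\end{equation}
By \eqref{G3}, the derivatives along $L_0$ of $\log\sigma$, $\log\varpi$, $\log\lambda$, $m/\varpi$ and $L_0m$ are all $O(\Lambda)$. Hence
\begin{equation}\label{LLambda}
|L_0\Lambda|\lesssim\Lambda^2 .
\end{equation}

\subsection{The energy inequality and Hardy's inequality}
The energy density is
$$\cQ(f)=g_0|L_0f|^2+hg_1|L_1f|^2+S(df,df)\approx|L_0f|^2+h|L_1f|^2+h\lambda^2|\p_Yf|^2 .$$

\begin{lemma}\label{energy}
There are $K\ge4$ and $A_0\ge1$, depending only on $\gamma$ and $d$, such that for all $A\ge A_0$, all $\theta>0$ and all test functions $f$,
\begin{align}
A^2\int Wh^{\theta-1}\cQ(f)&\lesssim\int Wh^{\theta-1}|\cL_\theta f|^2,\label{E1}\\
\int Wh^{\theta-1}\xi_0^2f^2&\lesssim\int Wh^{\theta-1}|L_0f|^2,\label{E2}\\
\int Wh^{\theta-1}f^2&\lesssim\int W\big(h^{\theta+1}|L_1f|^2+h^\theta|L_0f|^2\big).\label{E3}
\end{align}
The implicit constants depend only on $\gamma$, $d$ and $\theta$.
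\end{lemma}

\begin{proof}
No boundary terms arise in the integrations by parts below. At $t=\tau$ the functions $W$ and $W\xi_0$ vanish. At $h=0$ we use $L_0h=0$ and $G^{h\nu}=O(h)$.

\step{The energy inequality.}
Let $G'$ be the Lie derivative of $G$ along $L_0$. Then
$$2G(df,dL_0f)=L_0\big(G(df,df)\big)-G'(df,df).$$
Multiplying $\cL_\theta f$ by $Wh^{\theta-1}L_0f$ and integrating by parts gives
$$\int Wh^{\theta-1}\mathcal T=\int Wh^{\theta-1}\Big[-\cL_\theta f\,L_0f+\tfrac12G'(df,df)+\tfrac12(\dv L_0)\,G(df,df)\Big],$$
where
$$\mathcal T=\tfrac12\xi_0\cQ(f)-L_0f\,\big(hg_1\xi_1L_1f+S(df,\xi)\big).$$
By \eqref{cone} and the Cauchy--Schwarz inequality, $\mathcal T\ge\frac18\xi_0\cQ(f)$.

We compute $G'$ from \eqref{frame}. The bracket $[L_0,\p_j]$ has only $Y$-components, and $L_0S^{ij}=O(h\lambda^{3/2})$ by \eqref{G3}. Using \eqref{G5} as well, we find
$$|G'(df,df)|\lesssim\cQ(f)+h\lambda^{1/2}|L_1f||\p_Yf|+h\lambda^{3/2}|\p_Yf|^2\lesssim\lambda^{-1/2}\cQ(f).$$
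The constant here does not depend on $\theta$ or $A$. By \eqref{Lambda} we can therefore choose $K=K(\gamma,d)$ so that $\frac18K\Lambda\cQ(f)$ absorbs the last two terms of the identity. What remains is
$$\frac A8\int Wh^{\theta-1}\cQ(f)\le\int Wh^{\theta-1}|\cL_\theta f||L_0f| ,$$
which implies \eqref{E1}.

\step{The Hardy inequalities.}
By \eqref{LLambda} we may also take $K$ so large that $|L_0\xi_0|\le\frac12\xi_0^2$. Then $-L_0(W\xi_0)\ge\frac12W\xi_0^2$, and so
$$\frac12\int Wh^{\theta-1}\xi_0^2f^2\le\int Wh^{\theta-1}\xi_0\big(2|f||L_0f|+|\dv L_0|f^2\big).$$
For $A_0\ge4\sup|\dv L_0|$ this gives \eqref{E2}. Next, $L_1h^\theta=\theta h^{\theta-1}$, so
$$\theta\int Wh^{\theta-1}f^2=-\int Wh^\theta\big(2fL_1f-\xi_1f^2+f^2\dv L_1\big).$$
By \eqref{cone}, $|\xi_1|+|\dv L_1|\lesssim h^{-1/2}\xi_0$. The Cauchy--Schwarz inequality and \eqref{E2}, with $\theta+1$ in place of $\theta$, give \eqref{E3}.
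\end{proof}

From now on $K$ is fixed, and $C_0$ is an integer with
\begin{equation}\label{C0}
C_0\ge\alpha+d+1+\tfrac32K .
\end{equation}
It is essential that neither depends on $N$.

\subsection{The higher-order energy function}
Let $\zeta=\zeta_1(p)\,\zeta_2(\chi_h^0)$ be a fixed cutoff that equals $1$ on $D\setminus\cK$ and is a test function. Put $f=\zeta\psi$ and $\mathfrak c=\|\psi\|_{C^{N+2}(\cK)}$. Then
\begin{equation}\label{cut}
\|\psi-f\|_{C^{N+2}(D)}\lesssim\mathfrak c .
\end{equation}
Define
$$E=\sum_{|\beta|=N}\int Wh^{\alpha-1+n(\beta)}\,\cQ(\p^\beta f).$$
For $|\beta|\le N$ and $n=n(\beta)$ we claim that, uniformly in $A$,
\begin{equation}\label{lower}
\int Wh^{\alpha-1+n}|\p^\beta f|^2\lesssim E,\qquad\text{and if }n\ge1,\quad\int Wh^{\alpha-2+n}|\p^\beta f|^2\lesssim E .
\end{equation}
For $|\beta|=N$ these are \eqref{E2} and \eqref{E3}. For $|\beta|<N$, the first bound follows from \eqref{E2} by downward induction, because $L_0$ adds no $h$-derivative. The second then follows from \eqref{E3}, because $L_1$ adds at most one.

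\begin{lemma}[Removing the weight]\label{embed}
We have $\|f\|_{(N)}^2\le C_AE$.
\end{lemma}

\begin{proof}
Let $|\beta|\le N-C_0$, $n=n(\beta)$ and $l=N-|\beta|$. From a point $q\in D$ with first coordinate $h$, follow the rays $q+r\mathbf e$, where $\mathbf e$ has $Y_1$-component $1$, $h$-component in $[\frac12,1]$, and all other components in $[-1,1]$. We have $dt=-dY_1+o(1)$. So along each ray $\sigma\gtrsim r$, and the first coordinate is comparable to $h+r$. A ray can thus leave $D$ only through a region where $f=0$, and we stop it there.

Apply Taylor's formula of order $l$ on each ray and average over $\mathbf e$. This gives
$$|\p^\beta f(q)|\lesssim\int r^{l-1-d}\,|\p^l\p^\beta f|\,dq',$$
where the integral is over the union of the rays. The derivatives on the right have order $N$, with at most $n+l$ of them in $h$. Since $W\ge C_A^{-1}\sigma^{3K/2}$, the Cauchy--Schwarz inequality and \eqref{lower} give
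$$|\p^\beta f(q)|^2\le C_AE\int_0^1r^{2l-d-2-\frac32K}\,(h+r)^{-(\alpha-1+n+l)}\,dr .$$
By \eqref{C0} the exponent of $r$ is nonnegative, and the sum of the two exponents is at least $l-n-C_0$. So the integrand is $O\big(h^{-(|\beta|+n-N+C_0)_+}\big)$.
\end{proof}

\subsection{The differentiated equation}

\begin{lemma}\label{commute}
For $|\beta|=N$ and $n=n(\beta)$,
$$\int Wh^{\alpha-1+n}\,|\cL_{\alpha+n}\p^\beta f|^2\le C_1E+C_A\big(\mathfrak c+\|\psi\|_{(N-1)}^2\big)^2,$$
where $C_1$ does not depend on $A$.
\end{lemma}

\begin{proof}
Apply $\p^\beta$ to the identity $F[\chi^0+\psi]-F[\chi^0]=0$, and collect the terms that contain a derivative of $\psi$ of order greater than $N$. By Lemma \ref{linear},
\begin{equation}\label{commuted}
\cL_\alpha\p^\beta\psi+\sum_{\varrho}\beta_\varrho\,(\p_\varrho G^{\mu\nu})\,\p_\mu\p_\nu\p^{\beta-e_\varrho}\psi+\mathcal R=0 .
\end{equation}
Here $\varrho$ runs over the coordinates, $e_\varrho$ is the corresponding unit multi-index, and $\mathcal R$ contains derivatives of $\psi$ of order at most $N$. Call a term \emph{controlled} if its square, integrated against $Wh^{\alpha-1+n}$, obeys the bound in the lemma. By \eqref{cut} we may replace $\psi$ by $f$ in the linear terms.

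\step{Analysis of the top-order terms.}
Let $\varphi=\p^{\beta-e_\varrho}\psi$. Differentiate \eqref{frame}, noting that $\p_\varrho L_0$ has only $Y$-components and $\p_\varrho L_1$ has only $z$-components. Each resulting term, except the one coming from $S$, keeps a factor $L_0$ or $L_1$:
\begin{align*}
(\p_\varrho G^{\mu\nu})\p_\mu\p_\nu\varphi={}&O(1)\,L_0\p_z\varphi+O(h)\,L_1\p\varphi\\
&+(\p_\varrho h)\,g_1L_1^\nu\,L_1\p_\nu\varphi+(\p_\varrho S^{ij})\,\p_i\p_j\varphi .
\end{align*}
The derivatives $\p_z\varphi$ and $\p\varphi$ have order $N$, with at most $n$ and $n+1$ derivatives in $h$ respectively. So the first two terms are controlled, by the definition of $E$.

If $\p_\varrho$ is a $z$-derivative, the third term is zero. Also $\p_\varrho S=O(h\lambda)$ by \eqref{G3}, so the fourth term is controlled.

If $\p_\varrho=\p_h$, then $\p_z\varphi$ has only $n-1$ derivatives in $h$. Therefore $E$ bounds the integral of
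$$Wh^{\alpha-1+n}\big(|L_1\p_z\varphi|^2+\lambda^2|\p_Y\p_z\varphi|^2\big),$$
up to the error allowed by \eqref{cut}. Since $\p_hS=O(\lambda)$, the fourth term is controlled. The third term equals $g_1L_1\p^\beta\psi+O(1)L_1\p_z\varphi$, and its second part is controlled.

So, up to controlled terms, the sum in \eqref{commuted} equals $n\,g_1L_1\p^\beta\psi$. This combines with $\cL_\alpha\p^\beta\psi$ to give $\cL_{\alpha+n}\p^\beta\psi$.

\step{Analysis of $\mathcal R$.}
The remainder is a sum of monomials
$$b(q)\,h^\iota\prod_j\p^{\beta^j}\psi,\qquad \iota\in\{0,1\},$$
with at least one factor of $\psi$, where $b$ is a product of derivatives of $\chi^0$. Let $k_j=|\beta^j|\le N$ and $n_j=n(\beta^j)$. Lemma \ref{structure}(1) implies
\begin{equation}\label{count}
n_j\le n+1+\iota,\qquad \sum_j(k_j-2)_+\le N,\qquad \sum_j(k_j+n_j-2)\le N+n+2\iota .
\end{equation}
For the last inequality, observe that the quantity $|\beta'|+n(\beta')-2$ equals $0$ for $\chi_h$ and $\p_z^2\chi$, equals $1$ for $\chi_{hz}$, and equals $2$ for $\chi_{hh}$. Its sum over a monomial of $F$ is thus twice the power of $h$. Each $z$-derivative raises the sum by $1$. Each $h$-derivative either raises it by $2$ or removes the factor $h$. In particular, every summand in \eqref{count} is nonnegative.

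Call a factor \emph{low} if $k_j+n_j\le N-1-C_0$. Low factors are bounded by $\|\psi\|_{(N-1)}$.

Suppose that all factors are low, except possibly the first. The monomial is then $O(h^\iota|\p^{\beta^1}\psi|)$. By \eqref{count},
$$\alpha-1+n+2\iota\ge\max(\alpha-1,\ \alpha-2+n_1),$$
so it is controlled by \eqref{lower}.

Suppose instead that at least two factors are not low. Each of them has $k_j\ge(N-C_0)/2$. By \eqref{count}, each of them then has
$$k_j\le\tfrac12(N+C_0)+4\le N-1-C_0 ,$$
so it is bounded by means of \eqref{norm} at level $N-1$. Summing over these factors,
$$\sum(k_j+n_j-N+1+C_0)\le N+n+2\iota+2(3+C_0-N)\le n+2\iota .$$
The monomial is therefore $O(\|\psi\|_{(N-1)}^2h^{-n/2})$. It is controlled because $h^{\alpha-1}$ is integrable.
\end{proof}

\subsection{The a priori bound}
Apply \eqref{E1} to $\p^\beta f$ with $\theta=\alpha+n(\beta)$, and sum over $|\beta|=N$. Lemma \ref{commute} gives
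$$A^2E\le CE+C_A\big(\mathfrak c+\|\psi\|^2_{(N-1)}\big)^2,$$
with $C$ independent of $A$. The energy is finite because $\chi$ is smooth on $D$. Choose $A$ with $A^2\ge2C$. Lemma \ref{embed} and \eqref{cut} now prove Proposition \ref{apriori}. \qed

\section{Proof of the main theorem}

\subsection{The initial data}
Apply Lemma \ref{physical} to $\chi^0$, with $\tau=0$ and some small box size $\epsilon_0$. This gives a radius $r_0$ and a single-valued irrotational solution $U^0$ in $B_{2r_0}$, for small $t\le0$. It is a smooth physical vacuum solution except at $(t,x)=(0,0)$. Let $X^0_t$ be the map $X_t$ of $\chi^0$.

Choose $\epsilon<\epsilon_0$ with $X_0^0(\cB_\epsilon)\subset B_{r_0/2}$. Since $X_0^0(p)=0$ only for $p=0$, we can then choose $R$ such that $6R<\min(r(\epsilon),r_0)$ and
\begin{equation}\label{away}
X_0^0(\cB_\epsilon\setminus\cB_{\epsilon/2})\cap B_{6R}=\emptyset .
\end{equation}
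Near the annulus $\mathcal A=\{R/2\le|x|\le r_0\}$, the inverse function theorem shows that $\chi^0$ also defines $U^0$ as a smooth solution for small positive $t$.

Extend the enthalpy and the velocity potential of $U^0(t)$ smoothly from the gas to a neighborhood of $\mathcal A$, with $h<0$ in the vacuum. At $t=0$, extend them further to $\R^d$, with $h$ a negative constant far away. By Sard's theorem, a small change of $h$ away from $\mathcal A$ makes $0$ a regular value. We obtain an admissible irrotational state $\bar U$ that agrees with $U^0(0)$ near $\mathcal A$.

Now add to the enthalpy and the potential of $\bar U$ a cutoff times their increments between the times $0$ and $-\tau_0$. This gives admissible irrotational states $\tilde U_0$ that agree with $U^0(-\tau_0)$ near $\mathcal A$ and converge to $\bar U$ with all derivatives as $\tau_0\to0$.

Let $M-3$ bound $h+|v|$ in the gas for both $U^0$ and $\bar U$. Fix $\tau_0$ so small that $2\tau_0(c_M+M)<R/2$, and so that the solution $\tilde U$ with $\tilde U(-\tau_0)=\tilde U_0$ exists on $[-\tau_0,\tau_0]$ with $h+|v|\le M-2$. This is possible by Theorem \ref{lwp}. Lemma \ref{speed} gives
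\begin{equation}\label{ext}
\tilde U=U^0\quad\text{for }|t|\le\tau_0,\ \ R\le|x|\le\tfrac34r_0 .
\end{equation}

Let $U^\sharp$ be an admissible irrotational state that equals $\tilde U_0$ outside $B_R$ and represents $U^0(-\tau_0)$ in $B_{r_0}$. It is obtained by patching the two in $\{R/2\le|x|\le R\}$, where they agree in the gas. Set $t_0=-\tau_0$ and $B=B_{r_0}$. By Theorem \ref{lwp} and Lemma \ref{speed}, there is $\tau_1\in(0,\tau_0)$ such that the solution with data $U^\sharp$ exists on $[-\tau_0,-\tau_0+\tau_1]$ and equals $U^0$ there in $B_{3r_0/4}$.

Fix $N=3C_0+10$. We choose $\delta$ next, and $k$ and $\delta_*$ last. Let $U_0$ be as in Theorem \ref{main}, and let $U$ be its solution on the maximal interval $[-\tau_0,T)$. Let $U'$ be the solution with data
$$\tilde U_0+(U_0-U^\sharp).$$
By Theorem \ref{lwp}, a suitable choice of $k$ and $\delta_*$ ensures the following. The solution $U'$ exists on $[-\tau_0,\tau_0]$ and is as close as we wish to $\tilde U$ in $C^{N+3}$. On $[-\tau_0,-\tau_0+\tau_1]$, the solution $U$ exists and is as close as we wish to $U^0$ in $C^{N+3}$ over $B_{3r_0/4}$.

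\subsection{The continuity argument}
For $-\tau_0<\tau<\min(T,\tau_0)$, consider the following two statements.
\begin{itemize}
\item[(a)] The solution $U$ satisfies $h+|v|\le M$ on $[-\tau_0,\tau]$.
\item[(b)] There is a chart $\chi$ up to time $\tau$ with $\|\chi-\chi^0\|_{(N)}\le\delta$ that represents $U$. This means that $\Phi$ maps $D$ into the closure of the gas region of $U$, that $\Theta\circ\Phi$ is the identity, and that $V\circ\Phi=\chi_Y$.
\end{itemize}
We fix the additive constant by $\chi=\chi^0$ at $(t,p)=(-\tau_0,0)$. Both statements hold for $\tau\le-\tau_0+\tau_1$. We show that whenever they hold, they hold with better constants.

\step{The collar.}
The data of $U$ and $U'$ agree outside $B_R$. By (a) and Lemma \ref{speed},
\begin{equation}\label{UU}
U=U'\quad\text{outside }B_{2R},\ \text{ for }t\le\tau .
\end{equation}
By (b), $X_t$ is within $O(\delta)$ of $X_t^0$. By \eqref{away}, for small $\tau_0$ and $\delta$ the set $X_t(\cB_\epsilon\setminus\cB_{\epsilon/2})$ lies in $\{5R\le|x|\le\frac23r_0\}$. There $U$ is close to $U^0$, by \eqref{ext} and \eqref{UU}. So $U$ is close to $U^0$ on the whole image of the collar.

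The map $\Theta$ of $U^0$ is a local diffeomorphism near that image, with uniform bounds. For small $\delta$, therefore, $\Phi$ is on $\cK$ the local inverse of $\Theta$ that lies near the map $\Phi$ of $\chi^0$. By \eqref{dchi}, the norm $\mathfrak c=\|\chi-\chi^0\|_{C^{N+2}(\cK)}$ is as small as we wish, uniformly in $\tau$. Proposition \ref{apriori} gives
$$\|\chi-\chi^0\|_{(N)}\le C(\mathfrak c+\delta^2)\le\delta/2 ,$$
if we choose first $\delta$ and then $k$ and $\delta_*$.

\step{The chart covers the rest of the gas.}
We claim that
\begin{equation}\label{cover}
\overline{\Omega(t)}\cap B_{3R}\subset X_t(\cB_\epsilon).
\end{equation}
At the initial time this holds even in $B_{4R}$, by Lemma \ref{physical} and the closeness of $U_0$ to $U^\sharp$. A particle that lies in $B_{3R}$ at time $t$ has stayed in $B_{4R}$, by (a). By (b), $J\neq0$, so the relative boundary of $X_t(\cB_\epsilon)$ in $\overline{\Omega(t)}$ lies in the image of the lateral faces. That image is outside $B_{5R}$. So the particle has never left $X_t(\cB_\epsilon)$, which proves \eqref{cover}. Now \eqref{UU} and \eqref{cover} give $h+|v|\le M-1$.

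\step{Continuation.}
Since $J\ne0$ on $D$, \eqref{G2} gives $\lambda>0$ there. The inverse function theorem extends $X_t$ to slightly later times. The particles in $B_{3r_0/4}$ come from $B$, so the flow is irrotational there, and \eqref{dchi} extends $\chi$. Thus (a) and (b) persist beyond $\tau$.

Let $\tau^*$ be the supremum of the times for which (a) and (b) hold. The collar norms of every order are bounded uniformly in $\tau<\tau^*$, because $U'$ is smooth on $[-\tau_0,\tau_0]$ and $U$ is smooth on $[-\tau_0,-\tau_0+\tau_1]$. Proposition \ref{apriori} and induction on $N$ bound every derivative of $\chi$, uniformly in $\tau$. So $\chi$ extends to a smooth chart up to time $\tau^*$. By \eqref{lstar}, $\tau^*\lesssim\tau_0^2+\delta$, and so $\tau^*<\tau_0$.

Suppose that $\lambda_*(\tau^*)>0$. By Lemma \ref{physical} and \eqref{cover}, $U$ extends smoothly to $t=\tau^*$ in $B_{3R}$, with a graph as its boundary and $\nabla h\ne0$. Outside $B_{2R}$ it equals $U'$. So $U(\tau^*)$ is admissible, and $T>\tau^*$ by Theorem \ref{lwp}. Then (a) and (b) hold at $\tau^*$ and persist beyond it, which is a contradiction.

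Hence $\lambda_*(\tau^*)=0$. By \eqref{P1}, $\nabla h$ is unbounded as $t\uparrow\tau^*$. Therefore
$$T=\tau^*,\qquad \lambda_*(t)\approx T-t .$$

\subsection{The singularity}
Let $q_*$ be the point with $(t,s,h)=(T,s_*(T),0)$, and let $\Phi(q_*)=(T,x_*)$. By \eqref{lambda} and \eqref{G2}, $q_*$ is the only zero of $J$. Outside $B_{2R}$ the solution equals $U'$, which is smooth up to time $T$. In $B_{3R}$ it is described by the smooth function $\chi$, and $\Phi$ is one-to-one over $B_{3R}$ by Lemma \ref{physical}. This proves statements (1) and (4) of Theorem \ref{main}.

At time $t$ the minimum of $\lambda$ is $\lambda_*(t)\approx T-t$, and it is attained on $\{h=0\}$. Lemma \ref{physical} therefore gives the rates for $\nabla h=-D_tv$ and for $\mathrm{II}$, and the upper bound for $\nabla v$. At the boundary point with $u=u_*+\sqrt{\lambda_*}$ and $Y'=Y'_*$, we have $\lambda\approx\lambda_*$ and $m\approx\sqrt{\lambda_*}$, by \eqref{lambda} and \eqref{G1}. So $\dv v=g_1m/J\approx\lambda_*^{-3/2}$ there. This proves (2).

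Finally, $|\nabla h|\lesssim\lambda^{-1}\lesssim h^{-1}$ in $B_{3R}$, so $h^2(T,\cdot)$ is Lipschitz. Thus $c(T,\cdot)\in C^{1/4}$ and $h^2\lesssim\dist(x,\Gamma(T))$. Consider the integral curve of $L_1-m\hat\p_t$ that starts at $q_*$. It lies in $\{t=T\}$ and is parametrized by $h$. Along it $|s-s_*|\lesssim h$, so $\lambda\approx h$ and $|m|\lesssim h$. By \eqref{G4}, its image under $\Phi$ has speed $O(h)$. On this image, therefore,
$$h^2\lesssim\dist(x,\Gamma(T))\le|x-x_*|\lesssim h^2 .$$
This proves (3) and completes the proof of Theorem \ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{AS} L. Abbrescia and J. Speck, \emph{The emergence of the Cauchy horizon from the crease for 3D compressible Euler flow}, arXiv:2609.03101.

\bibitem{Al} S. Alinhac, \emph{Blowup of small data solutions for a quasilinear wave equation in two space dimensions}, Ann. of Math. {\bf 149} (1999), 97--127.

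\bibitem{BSV} T. Buckmaster, S. Shkoller and V. Vicol, \emph{Formation of point shocks for 3D compressible Euler}, Comm. Pure Appl. Math. {\bf 76} (2023), 2073--2191.

\bibitem{Ca} R. Camassa, R. D'Onofrio, G. Falqui, G. Ortenzi and M. Pedroni, \emph{Evolution of interface singularities in shallow water equations with variable bottom topography}, arXiv:2201.01619.

\bibitem{CG} G. F. Carrier and H. P. Greenspan, \emph{Water waves of finite amplitude on a sloping beach}, J. Fluid Mech. {\bf 4} (1958), 97--109.

\bibitem{Ch} D. Christodoulou, \emph{The Formation of Shocks in 3-Dimensional Fluids}, EMS Monographs in Mathematics, 2007.

\bibitem{CF} R. Courant and K. O. Friedrichs, \emph{Supersonic Flow and Shock Waves}, Interscience, 1948.

\bibitem{CLS} D. Coutand, H. Lindblad and S. Shkoller, \emph{A priori estimates for the free-boundary 3D compressible Euler equations in physical vacuum}, Comm. Math. Phys. {\bf 296} (2010), 559--587.

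\bibitem{CS} D. Coutand and S. Shkoller, \emph{Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum}, Arch. Ration. Mech. Anal. {\bf 206} (2012), 515--616.

\bibitem{Da} C. M. Dafermos, \emph{The second law of thermodynamics and stability}, Arch. Ration. Mech. Anal. {\bf 70} (1979), 167--179.

\bibitem{HJ} M. Had\v zi\'c and J. Jang, \emph{Expanding large global solutions of the equations of compressible fluid mechanics}, Invent. Math. {\bf 214} (2018), 1205--1266.

\bibitem{IT} M. Ifrim and D. Tataru, \emph{The compressible Euler equations in a physical vacuum: a comprehensive Eulerian approach}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire {\bf 41} (2024), 405--495; arXiv:2007.05668.

\bibitem{JLM1} J. Jang, J. Liu and N. Masmoudi, \emph{Waiting time solutions in gas dynamics}, arXiv:2501.07831.

\bibitem{JLM2} J. Jang, J. Liu and N. Masmoudi, \emph{Gradient blowup of smooth vacuum solutions to 1D compressible Euler equations}, arXiv:2605.00407.

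\bibitem{JM} J. Jang and N. Masmoudi, \emph{Well-posedness of compressible Euler equations in a physical vacuum}, Comm. Pure Appl. Math. {\bf 68} (2015), 61--111.

\bibitem{JT} H. K. Jenssen and C. Tsikkou, \emph{Non-isentropic cavity flow for the multi-d compressible Euler system}, arXiv:2509.16435.

\bibitem{Ki} J. Kim, \emph{On smooth holosphere solutions to compressible Euler equation}, arXiv:2608.30443.

\bibitem{KWYY} S. Klainerman, Q. Wang, S. Yang and P. Yu, \emph{Inevitable shock formation for 3-D compressible Euler flows}, arXiv:2608.09843.

\bibitem{LY} T.-P. Liu and T. Yang, \emph{Compressible Euler equations with vacuum}, J. Differential Equations {\bf 140} (1997), 223--237.

\bibitem{LS} J. Luk and J. Speck, \emph{Shock formation in solutions to the 2D compressible Euler equations in the presence of non-zero vorticity}, Invent. Math. {\bf 214} (2018), 1--169.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, \emph{On the implosion of a compressible fluid I, II}, Ann. of Math. {\bf 196} (2022), 567--778 and 779--889.

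\bibitem{Ol} O. A. Oleinik, \emph{On the Cauchy problem for weakly hyperbolic equations}, Comm. Pure Appl. Math. {\bf 23} (1970), 569--586.

\bibitem{Pa} Y. S. Park, \emph{Exact linearisation of the nonlinear shallow-water equations over a moving bottom: classification, wave generation and run-up}, arXiv:2609.26253.

\bibitem{SS} S. Shkoller and T. C. Sideris, \emph{Global existence of near-affine solutions to the compressible Euler equations}, Arch. Ration. Mech. Anal. {\bf 234} (2019), 115--180.

\bibitem{Si} T. C. Sideris, \emph{Formation of singularities in three-dimensional compressible fluids}, Comm. Math. Phys. {\bf 101} (1985), 475--485.

\end{thebibliography}

\end{document}
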